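\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{\sc Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\evec}{\mathbf{e}}
\newcommand{\zevec}{\mathbf{0}}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\og}{\preccurlyeq}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Non-existence of bi-infinite polymers by counting]
{A counting proof of the non-existence of bi-infinite polymer Gibbs measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

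\begin{abstract}
We give a short proof of the theorem of Busani and Sepp\"al\"ainen that, in almost every environment, each bi-infinite Gibbs measure of the planar inverse-gamma directed polymer is carried by straight lines. The proof does not use exact solvability, fluctuation exponents or asymptotic directions. It applies to every stationary environment that satisfies a continuity condition on the free energy at the coordinate axes, and in particular to all i.i.d.\ weights whose logarithm has a moment of order $p>2$. The ingredients are path crossing, martingale convergence and the pigeonhole principle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Directed polymers}
In the planar \emph{directed polymer model} every vertex $x\in\Z^2$ carries a positive random weight $Y_x$, and an up-right path between two given vertices is sampled with probability proportional to the product of the weights it visits. The model goes back to Huse and Henley \cite{HH}, and \cite{Com} surveys its mathematical theory. The case of i.i.d.\ inverse-gamma weights was shown by Sepp\"al\"ainen \cite{Sep} to have explicit stationary versions, from which he derived its Kardar--Parisi--Zhang (KPZ) fluctuation exponents.

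\subsection{Infinite polymers}
A \emph{polymer Gibbs measure} is a distribution on infinite paths under which each finite segment, given the rest of the path, is a point-to-point polymer. Measures of this kind on semi-infinite paths were constructed in \cite{GRSY} for inverse-gamma weights and in \cite{BL} for a model in continuous space. Janjigian and Rassoul-Agha \cite{JR} treated general i.i.d.\ weights on $\Z^2$ and related these measures to limits of ratios of partition functions, that is, to Busemann functions. Recently Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS1} showed that the extreme semi-infinite Gibbs measures with a given root form a closed and totally ordered set.

\subsection{Bi-infinite polymers}
A point mass on a horizontal or vertical line is trivially a bi-infinite Gibbs measure, and the question is whether anything other than mixtures of these can occur. Measures with a prescribed deterministic direction were excluded in \cite{JR} under a regularity hypothesis on the free energy. The difficulty lies in directions that depend on the environment.

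Busani and Sepp\"al\"ainen \cite{BS} settled the question for inverse-gamma weights. Their proof combines the KPZ wandering exponent, the joint law of two stationary polymers, a bound on the maximum of a random walk, and results of \cite{JR} on the axis directions. They expected the theorem to hold for general weights. At zero temperature, bi-infinite geodesics were excluded in solvable last-passage models in \cite{BHS,BBS,GJR}. A recent preprint of OpenAI \cite{OAI} treats planar first-passage percolation with general continuous weights, by combining the theory of Ahlberg and Hoffman \cite{AH} with perturbations of the environment.

This paper gives an elementary proof of the theorem of \cite{BS}. The same proof gives the extension to general weights, which to our knowledge is new. A nontrivial tail-trivial Gibbs measure visits $x$ with probability proportional to $f(x)g(x)/Y_x$, where $f$ and $g$ are limits of partition functions from the far past and the far future. Three facts about the pairs $(f,g)$ drive the argument.
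\begin{enumerate}[(i)]\itemsep=3pt
\item The functions $f$ are totally ordered, and so are the functions $g$. On a square of side of order $N$, each of these families is therefore described by one real coordinate, whose typical size is $O(N)$.
\item The coordinates of two different functions drift infinitely far apart as $N\to\infty$. This is a consequence of tail triviality.
\item One pair is never strictly larger than another in both components.
\end{enumerate}
Suppose that nontrivial Gibbs measures exist. By stationarity, order $N$ different ones have their peaks on the antidiagonal of the square. By (i) and (iii) their coordinates lie on a monotone curve of length $O(N)$. By (ii) and the decay of each measure away from its peak, their spacing on this curve tends to infinity. These statements are incompatible. Fact (iii) comes from a similar count, over the whole square instead of its antidiagonal.

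For inverse-gamma weights, the only result we quote beyond basic probability is a textbook measurable selection theorem. The law of the weights enters through a single application of Jensen's inequality. Unlike \cite{BS}, we obtain no rate of decay for the probability that a long polymer passes through the origin.

Several ideas have precedents. Factoring crossing probabilities into a past and a future part, and comparing each part by path crossing, is also the starting point of \cite{BBS,BS}. The limits $f,g$ and their order are bi-infinite versions of constructions in \cite{JR,JRS1}, and (ii) is the classical minimality argument of Martin boundary theory. That axis directions can be handled through the free energy at the boundary is known from \cite{Mar,JR}. The proof in \cite{OAI} likewise excludes branching first and then charges measurably selected paths an arbitrarily large cost against a finite budget. There the cost is created by raising weights, whereas here it is supplied by positive temperature. The count behind (iii) is in the tradition of Burton--Keane \cite{BK} and Licea--Newman \cite{LN}, and a discrete Green's formula related in spirit to our Lemma \ref{lm:tele} appears in \cite{JRS2}.

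\subsection{Organization of the paper}
Section \ref{sec:gibbs} defines the model and states the results. Section \ref{sec:pure} establishes (i) and (ii), Section \ref{sec:square} establishes (iii), and Section \ref{sec:main} carries out the final count. Appendix \ref{app:gen} proves two standard facts about polymers. Appendix \ref{app:axes} contains the elementary bounds on mean free energies.

\subsection{Notation and conventions}
For $x=(x_1,x_2)\in\Z^2$ let $|x|_1=|x_1|+|x_2|$. The origin is $\zevec$ and the unit vectors are $\evec_1,\evec_2$. We write $x\le y$ for the coordinatewise order, and $x\og y$ for the \emph{down-right order}: $x_1\le y_1$ and $x_2\ge y_2$. Each level $L_n=\{x:x_1+x_2=n\}$ is totally ordered by $\og$. Squares are denoted by $B_N=[-N,N]^2\cap\Z^2$, $N\ge1$.

Environments $\w=(Y_x)$ are elements of $\Omega=(0,\infty)^{\Z^2}$, with translations $(T_y\w)_x=Y_{x+y}$. Their law $\P$ is a completed Borel probability measure, with expectation $\E$. If $\mu$ is a distribution on paths, $\mu(x)$ is the probability that the path visits $x$, and $\mu(x,y)$ is the probability that it uses the edge from $x$ to $y$.

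\section{Polymer Gibbs measures}\label{sec:gibbs}

\subsection{Directed polymers}
Paths take steps $\evec_1$ and $\evec_2$ and are indexed so that the $k$th vertex lies on $L_k$. The coordinate variables are $X_k$, and $X_{k:l}=(X_k,\dots,X_l)$. Let $\X_{u,v}$ be the set of paths from $u$ to $v$. The partition function and, for $u\le v$, the quenched polymer distribution are
\[
Z_{u,v}=\sum_{\pi\in\X_{u,v}}\prod_{x\in\pi}Y_x
\qquad\text{and}\qquad
Q_{u,v}\{\pi\}=\frac1{Z_{u,v}}\prod_{x\in\pi}Y_x .
\]
Thus $Z_{u,v}=0$ unless $u\le v$. Splitting paths at $x$ gives
\begin{equation}\label{Qx}
Q_{u,v}(x)=\frac{Z_{u,x}Z_{x,v}}{Y_xZ_{u,v}} .
\end{equation}
Given that it visits a certain vertex, the path traced backward from that vertex is a Markov chain under $Q_{u,v}$. From $x\ge u$, $x\ne u$, this chain steps down and left with the respective probabilities
\begin{equation}\label{ab}
a^u_x=\frac{Y_xZ_{u,x-\evec_2}}{Z_{u,x}}
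\qquad\text{and}\qquad
b^u_x=\frac{Y_xZ_{u,x-\evec_1}}{Z_{u,x}}=1-a^u_x .
\end{equation}
The path crossing inequality, proved in Appendix \ref{app:cross}, states that
\begin{equation}\label{cross}
Z_{u,x'}Z_{u',x}\le Z_{u,x}Z_{u',x'}\qquad\text{if $u\og u'$ and $x\og x'$.}
\end{equation}
The choice $x'=x-\evec_2$ shows that, wherever these quantities are defined,
\begin{equation}\label{mono}
u\og u'\quad\Longrightarrow\quad a^u_x\le a^{u'}_x\ \text{ and }\ b^u_x\ge b^{u'}_x .
\end{equation}

\subsection{Infinite Gibbs measures}
Let $\X$ be the Polish space of bi-infinite paths. A path is a \emph{straight line} if all its steps are equal. The tail $\sigma$-algebra is $\cT=\bigcap_n\sigma(X_k:|k|\ge n)$.

\begin{definition}
A probability measure $\mu$ on $\X$ is a \emph{bi-infinite Gibbs measure} in environment $\w$ if, for all $k\le l$, the conditional law of $X_{k:l}$ given $(X_i: i\le k\text{ or }i\ge l)$ is $Q_{X_k,X_l}$. It is \emph{pure} if in addition it is trivial on $\cT$. We denote by $\cP^\w$ the set of pure Gibbs measures that are \emph{not} carried by straight lines.
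\end{definition}

Let $\cC$ be the countable family of events $\{X_{k:l}=\pi\}$, where $\pi$ is a finite path. For a Gibbs measure $\mu$, backward martingale convergence gives
\begin{equation}\label{bmc}
Q_{X_{-n},X_n}(A)\longrightarrow\mu(A\,|\,\cT)\qquad\text{$\mu$-a.s.\ and in $L^1(\mu)$, for all $A\in\cC$.}
\end{equation}
Since $\cC$ determines measures on $\X$, the measure $\mu$ is pure exactly when the limit equals $\mu(A)$ for all $A\in\cC$. The next lemma is standard \cite[Chapter 7]{Geo}, and Appendix \ref{app:dec} recalls the proof.

\begin{lemma}\label{lm:dec}
Every bi-infinite Gibbs measure is a mixture of pure ones.
\end{lemma}

\subsection{Non-existence of bi-infinite Gibbs measures}
The inverse-gamma distribution with parameter $\theta>0$ has density $\Gamma(\theta)^{-1}s^{-1-\theta}e^{-1/s}$ on $(0,\infty)$. Here is the main theorem of \cite{BS}.

\begin{theorem}\label{thm:main}
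Let the weights be i.i.d.\ inverse-gamma variables with any parameter $\theta>0$. Then for $\P$-almost every $\w$, every bi-infinite Gibbs measure in environment $\w$ gives probability one to the set of straight lines.
\end{theorem}

The proof uses only the following property of $\P$.

\medskip\noindent{\bf Assumption (H).} $\P$ is translation invariant, $\E|\log Y_\zevec|<\infty$, and for each $\e>0$ there is $K<\infty$ such that
\begin{equation}\label{H}
\E\log Z_{\zevec,x}-(|x|_1+1)\,\E\log Y_\zevec\le\e|x|_1+K(x_1\wedge x_2)\qquad\text{for all }x\ge\zevec .
\end{equation}

\begin{theorem}\label{thm:gen}
The conclusion of Theorem \ref{thm:main} holds for every $\P$ that satisfies {\rm(H)}.
\end{theorem}

Lemma \ref{lm:H} verifies (H) for inverse-gamma weights, and also for all i.i.d.\ weights with $\E|\log Y_\zevec|^p<\infty$ for some $p>2$.

Assumption (H) is in force throughout Sections \ref{sec:pure}--\ref{sec:main}. It is preserved when the lattice is transformed by the \emph{transposition} $(x_1,x_2)\mapsto(x_2,x_1)$ or by the \emph{reflection} $x\mapsto-x$. Both maps take $\cP^\w$ onto the corresponding set for the transformed environment. By Lemma \ref{lm:dec}, our task is to show that $\cP^\w$ is almost surely empty.

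\section{Pure Gibbs measures and eternal solutions}\label{sec:pure}

\subsection{Random states}
We use the Jankov--von Neumann selection theorem in the following form \cite[Theorems 29.7 and 29.9]{Kec}. If $S$ is a Polish space and $R\subset\Omega\times S$ is Borel, then the projection $E$ of $R$ to $\Omega$ is $\P$-measurable, and there is a $\P$-measurable map $s:E\to S$ with $(\w,s(\w))\in R$ for all $\w\in E$.

The relation $\mu\in\cP^\w$ is Borel in $(\w,\mu)$. Indeed, the Gibbs property consists of countably many identities between cylinder probabilities, purity says that $\int|Q_{X_{-n},X_n}(A)-\mu(A)|\,d\mu\to0$ for all $A\in\cC$, and the straight lines form a countable subset of $\X$.

A \emph{random state} on an event $E$ is a measurable map that assigns to each $\w\in E$ a measure $\mu=\mu^\w\in\cP^\w$. A vertex $y$ is then called \emph{marked} if $T_y\w\in E$. For marked $y$ we let $\mu_y\in\cP^\w$ be the image of $\mu^{T_y\w}$ under translation of paths by $y$.

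\subsection{Transition probabilities}
Let $\mu\in\cP^\w$. By \eqref{bmc}, a typical path of $\mu$ provides vertices $u_n\in L_{-n}$ and $v_n\in L_n$ such that
\begin{equation}\label{uv}
Q_{u_n,v_n}(A)\longrightarrow\mu(A)\qquad\text{for all }A\in\cC .
\end{equation}
We never need these vertices to depend measurably on $\w$. If $\mu(x)>0$, then $u_n\le x\le v_n$ for large $n$, and
\begin{equation}\label{ablim}
a^{u_n}_x\longrightarrow a_x:=\frac{\mu(x-\evec_2,x)}{\mu(x)},\qquad
b^{u_n}_x\longrightarrow b_x:=\frac{\mu(x-\evec_1,x)}{\mu(x)} .
\end{equation}
The Markov property passes to the limit. Under $\mu$, the path traced backward from a visited vertex is a Markov chain with transition probabilities $a_x,b_x$. The first lemma says that these are seldom small.

\begin{lemma}\label{lm:tight}
Let $\mu$ be a random state on $E$. For finite nonempty $S\subset\Z^2$ put
\[
D_S=\frac1{|S|}\sum_{z\in S:\,\mu(z)>0}\log\frac1{b_z}\ \in[0,\infty].
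\]
Then $\sup_S\P(E\cap\{D_S>C\})\to0$ as $C\to\infty$. The same is true with $a_z$ in place of $b_z$.
\end{lemma}

\begin{proof}
Every measure in $\cP^\w$ charges some horizontal edge. Hence $E$ is the countable union of the events $E_{x,\delta}=E\cap\{\mu(x)>0,\ b_x>\delta\}$ over $x\in\Z^2$ and rational $\delta>0$. It suffices to prove the claim with one $E_{x,\delta}$ in place of $E$.

Let $\e>0$. Lemma \ref{lm:w} gives $K<\infty$ and deterministic vertices $w_n\in L_{-n}$, in a nearly vertical direction, such that for every $z$
\[
\varlimsup_{n\to\infty}\E\, b^{w_n}_z\le\e
\qquad\text{and}\qquad
\varlimsup_{n\to\infty}\E\log(1/b^{w_n}_z)\le K .
\]
Take $\w\in E_{x,\delta}\cap\{D_S>C\}$. For each $n$, either $w_n\og u_n$ or $u_n\og w_n$. When $n$ is large, \eqref{mono} and \eqref{ablim} give in these two cases, respectively,
\[
b^{w_n}_x>\delta\qquad\text{or}\qquad\frac1{|S|}\sum_{z\in S}\log\frac1{b^{w_n}_z}>C .
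\]
By Fatou's lemma and Markov's inequality, $\P(E_{x,\delta}\cap\{D_S>C\})\le\e/\delta+K/C$ for all $S$. Let $C\to\infty$ and then $\e\to0$. Transposition gives the claim for $a_z$.
\end{proof}

\begin{lemma}\label{lm:supp}
There is a translation invariant Borel set $\Omega_0$ with $\P(\Omega_0)=1$ such that, for $\w\in\Omega_0$, every $\mu\in\cP^\w$ charges every edge of $\Z^2$.
\end{lemma}

\begin{proof}
Let $E$ be the event that some $\mu\in\cP^\w$ fails to charge some edge, and select such a $\mu$ as a random state on $E$. Lemma \ref{lm:tight} with $S=\{z\}$ shows that, almost surely on $E$, $\mu$ charges both edges into every vertex $z$ with $\mu(z)>0$. By reflection it also charges both edges out of such a vertex. As $\Z^2$ is connected, it charges all edges. Thus $\P(E)=0$. To obtain $\Omega_0$, remove from $\Omega$ all translates of a Borel null set that contains $E$.
\end{proof}

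From now on all environments are taken from $\Omega_0$.

\subsection{Eternal solutions}
Functions $f,g:\Z^2\to(0,\infty)$ are a \emph{forward solution} and a \emph{backward solution}, respectively, if for all $x$
\begin{equation}\label{sol}
f(x)=Y_x\bigl(f(x-\evec_1)+f(x-\evec_2)\bigr),\qquad
g(x)=Y_x\bigl(g(x+\evec_1)+g(x+\evec_2)\bigr).
\end{equation}
We identify positive functions that differ by a constant factor. For two such functions write $f\og f'$ if $f'/f$ is nondecreasing in the down-right order, and $f\prec f'$ if moreover $f\ne f'$. This is a partial order. For finite $A\subset\Z^2$ let
\[
d_A(f,f')=\max_A\log(f'/f)-\min_A\log(f'/f).
\]
A forward solution is determined by the numbers $a_x(f)=Y_xf(x-\evec_2)/f(x)\in(0,1)$, because $1-a_x(f)=Y_xf(x-\evec_1)/f(x)$. If $f\og f'$, then $a_x(f)\le a_x(f')$ for all $x$.

Let $\mu\in\cP^\w$. By \eqref{ab}, \eqref{ablim} and Lemma \ref{lm:supp}, the ratio of the values of $Z_{u_n,\cdot}$ at the two ends of any edge has a positive finite limit, which is a Borel function of $(\w,\mu)$. By reflection the same holds for $Z_{\cdot,v_n}$. Consequently
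\begin{equation}\label{fg}
f(x)=\lim_{n\to\infty}\frac{Z_{u_n,x}}{Z_{u_n,\zevec}}
\qquad\text{and}\qquad
g(x)=\lim_{n\to\infty}\frac{Z_{x,v_n}}{Z_{\zevec,v_n}}
\end{equation}
define a forward and a backward solution. We call $(f,g)$ the \emph{pair of} $\mu$. It satisfies $a_x(f)=a_x$, and by \eqref{Qx} there is a constant $c>0$ such that
\begin{equation}\label{prod}
\mu(x)=c\,f(x)g(x)/Y_x\qquad\text{for all }x\in\Z^2 .
\end{equation}
The pairs of $\mu'$, $\mu_y$ and $\mu'_y$ are denoted by $(f',g')$, $(f_y,g_y)$ and $(f'_y,g'_y)$.

\begin{lemma}\label{lm:pair}
Let $\mu,\mu'\in\cP^\w$.
\begin{enumerate}[{\rm(a)}]
\item Either $f\og f'$ or $f'\og f$.
\item If $f\ne f'$, then $d_{B_N}(f,f')\to\infty$ as $N\to\infty$.
\end{enumerate}
Both statements also hold for $g$ and $g'$.
\end{lemma}

\begin{proof}
(a) Let $u_n,u'_n\in L_{-n}$ be the vertices in \eqref{uv} for $\mu$ and $\mu'$. After exchanging the two measures if necessary, $u_n\og u'_n$ for infinitely many $n$. Along these $n$, \eqref{cross} and \eqref{fg} give $f(x')f'(x)\le f(x)f'(x')$ whenever $x\og x'$. This says that $f\og f'$.

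(b) The sequence $d_{B_N}(f,f')$ is nondecreasing. If it is bounded, so is the function $h=f'/f$. Equation \eqref{sol} for $f'$ reads
\[
h(x)=b_x\,h(x-\evec_1)+a_x\,h(x-\evec_2).
\]
Hence for $x\in L_k$ the process $(h(X_{k-n}))_{n\ge0}$ is a bounded martingale under $\mu(\,\cdot\,|\,X_k=x)$. Its limit is the tail variable $\varlimsup_nh(X_{-n})$, which is $\mu$-almost surely a constant. So $h(x)$ equals that constant for every $x$, that is, $f=f'$.

Reflection gives the statements for $g$ and $g'$.
\end{proof}

\subsection{A real coordinate for solutions}
For a positive function $f$ on $\Z^2$ define
\[
\sigma_N(f)=\log\frac{f(2N,-2N)}{f(-2N,2N)} .
\]
The two corners in this formula are the largest and the smallest point of $B_{2N}$ in the down-right order. Therefore
\begin{equation}\label{iso}
f\og f'\quad\Longrightarrow\quad\sigma_N(f')-\sigma_N(f)=d_{B_{2N}}(f,f').
\end{equation}
In particular, within a totally ordered family, $\sigma_N(f)<\sigma_N(f')$ implies $f\prec f'$.

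\begin{lemma}\label{lm:lin}
Let $\mu$ be a random state and $\e>0$. There is $C<\infty$ such that, for all $N\ge1$ and $y\in\Z^2$,
\[
\P\bigl\{y\text{ is marked and }|\sigma_N(f_y)|\vee|\sigma_N(g_y)|>CN\bigr\}\le\e .
\]
\end{lemma}

\begin{proof}
After the environment is translated by $y$, the variable $\sigma_N(f_y)$ becomes the sum of the increments of $\log f$ along the top and right sides of $B_{2N}-y$. There are $4N$ horizontal and $4N$ vertical increments. They satisfy
\[
\Bigl|\log\frac{f(z)}{f(z-\evec_1)}\Bigr|\le|\log Y_z|+\log\frac1{b_z},\qquad
\Bigl|\log\frac{f(z)}{f(z-\evec_2)}\Bigr|\le|\log Y_z|+\log\frac1{a_z}.
\]
Apply Markov's inequality to the sum of the terms $|\log Y_z|$, and Lemma \ref{lm:tight} to the remaining terms on each of the two sides. Reflection gives the bound for $g_y$.
\end{proof}

\section{Estimates in a large square}\label{sec:square}

This section shows that no pair exceeds another strictly in both components. We begin with two deterministic lemmas.

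Let $F$ be any forward solution and $G$ any backward solution. Give each edge $(x,z)$, $z\in\{x+\evec_1,x+\evec_2\}$, the mass $F(x)G(z)$. By \eqref{sol}, the total mass of the edges into $x$ and that of the edges out of $x$ both equal $F(x)G(x)/Y_x$. Hence
\[
\langle F,G\rangle=\sum_{x\in L_n}F(x)G(x)/Y_x\ \in(0,\infty]
\]
does not depend on $n$. If it is finite, we call $(F,G)$ \emph{summable} and put
\[
p_{F,G}(x)=\frac{F(x)G(x)}{Y_x\langle F,G\rangle},\qquad p_{F,G}(x,z)=\frac{F(x)G(z)}{\langle F,G\rangle}.
\]

\begin{lemma}\label{lm:sand}
Let $\mu,\mu'\in\cP^\w$, and suppose that $f\og F\og f'$ and $g\og G\og g'$. Then $(F,G)$ is summable, and $p_{F,G}(y)\ge\frac12\bigl(\mu(y)\wedge\mu'(y)\bigr)$ for every $y$.
\end{lemma}

\begin{proof}
Let $q(x)=F(x)G(x)/Y_x$. By \eqref{prod}, both $q(x)/\mu(x)$ and $\mu'(x)/q(x)$ are nondecreasing in the down-right order. So $q(x)/q(y)$ is at most $\mu(x)/\mu(y)$ when $x\og y$, and at most $\mu'(x)/\mu'(y)$ when $y\og x$. Summing over the level of $y$ gives $\langle F,G\rangle/q(y)\le1/\mu(y)+1/\mu'(y)$.
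\end{proof}

\begin{lemma}\label{lm:tele}
Suppose that $F\og F'$ and that $(F,G)$ and $(F',G)$ are summable. Then
\[
\sum_{x\in\Z^2}p_{F,G}(x)\,p_{F',G}(x)\,\bigl(a_x(F')-a_x(F)\bigr)\le2,
\]
and all terms of the sum are nonnegative.
\end{lemma}

\begin{proof}
Nonnegativity follows from $F\og F'$. Abbreviate $p=p_{F,G}$ and $p'=p_{F',G}$, and let
\[
H_n=\sum_{x,x'\in L_n}p(x)p'(x')\sgn(x'_1-x_1)\ \in[-1,1].
\]
Let $m(e)$ be the first coordinate of the midpoint of an edge $e$. We evaluate in two ways the sum
\[
H=\sum_{e,e'}p(e)p'(e')\sgn\bigl(m(e')-m(e)\bigr)
\]
over pairs of edges from $L_{n-1}$ to $L_n$.

First group the edges by their initial vertices $x,x'\in L_{n-1}$. The terms with $x\ne x'$ add up to $H_{n-1}$. The terms with $x=x'$ contribute
\[
p(x,x+\evec_2)\,p'(x,x+\evec_1)-p(x,x+\evec_1)\,p'(x,x+\evec_2),
\]
which vanishes because $p$ and $p'$ share the factor $G$. So $H=H_{n-1}$.

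Next group the edges by their terminal vertices $x,x'\in L_n$. The terms with $x\ne x'$ add up to $H_n$. The terms with $x=x'$ contribute
\begin{multline*}
p(x-\evec_1,x)\,p'(x-\evec_2,x)-p(x-\evec_2,x)\,p'(x-\evec_1,x)\\
=p(x)p'(x)\bigl(a_x(F')-a_x(F)\bigr).
\end{multline*}
Thus level $n$ contributes $H_{n-1}-H_n$ to the sum in the lemma, and that sum telescopes.
\end{proof}

\begin{theorem}\label{thm:anti}
Almost surely there are no $\mu,\mu'\in\cP^\w$ such that $f\prec f'$ and $g\prec g'$.
\end{theorem}

\begin{proof}
Suppose that such measures exist with positive probability. If $f\prec f'$, then $a_x(f)<a_x(f')$ for some $x$. By countable additivity and translation invariance there is $\delta>0$ such that, on an event $E$ of positive probability, some $\mu,\mu'\in\cP^\w$ satisfy
\begin{equation}\label{branch}
f\prec f',\qquad g\prec g',\qquad\mu(\zevec)\wedge\mu'(\zevec)\ge\delta,\qquad a_\zevec(f')-a_\zevec(f)\ge3\delta .
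\end{equation}
These conditions are Borel, so we can select $\mu,\mu'$ as random states on $E$. At each marked vertex $y$, the measures $\mu_y,\mu'_y$ satisfy \eqref{branch} with $y$ in place of $\zevec$.

\smallskip
\emph{Step 1: many vertices are good.} Take $C$ from Lemma \ref{lm:lin}, valid for both $\mu$ and $\mu'$ with $\e=\P(E)/8$. Then fix any $M>0$. Call a marked vertex $y\in B_N$ \emph{good} if the values of $\sigma_N$ at $f_y,f'_y,g_y,g'_y$ all lie in $[-CN,CN]$ and
\begin{equation}\label{long}
\sigma_N(g'_y)-\sigma_N(g_y)>M .
\end{equation}
By \eqref{iso}, the left side of \eqref{long} is at least $d_{y+B_N}(g_y,g'_y)=d_{B_N}(g,g')\circ T_y$. By Lemma \ref{lm:pair}(b), $d_{B_N}(g,g')\to\infty$ on $E$. Hence for large $N$ every $y\in B_N$ is good with probability at least $\P(E)/2$.

\smallskip
\emph{Step 2: two short lists of solutions.} Fix $\w$. Partition $\R$ into intervals of length $\delta$, and sort the functions $f_y,f'_y$ of all good $y$ into bins according to the interval that contains their $\sigma_N$-value. These functions are totally ordered by Lemma \ref{lm:pair}(a). Keep the smallest and the largest member of each nonempty bin, and list the functions kept as $F_1\prec\dots\prec F_I$. Sort the functions $g_y$ of the good $y$ in the same way, but with intervals of length $M$. Keep the largest member of each nonempty bin, and call these $G_1,\dots,G_J$. Then
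\[
I\le4CN/\delta+4\qquad\text{and}\qquad J\le2CN/M+2 .
\]
For $i<I$ and $j\le J$ put
\[
W_{ij}(x)=p_{F_i,G_j}(x)\,p_{F_{i+1},G_j}(x)\,\bigl(a_x(F_{i+1})-a_x(F_i)\bigr)\ge0
\]
if both pairs are summable, and $W_{ij}(x)=0$ otherwise. By Lemma \ref{lm:tele},
\begin{equation}\label{budget}
\sum_{x\in\Z^2}\sum_{i,j}W_{ij}(x)\le2IJ .
\end{equation}

\smallskip
\emph{Step 3: each good vertex contributes to \eqref{budget}.} Let $y$ be good, and let $G_j$ be the largest member of the bin of $g_y$. By \eqref{long}, $\sigma_N(G_j)<\sigma_N(g'_y)$, and so
\[
g_y\og G_j\og g'_y .
\]
For forward solutions $F\og F'$, since $y,y-\evec_2\in B_{2N}$ and $a_y(\cdot)\le1$, \eqref{iso} gives
\[
a_y(F')-a_y(F)\le\log a_y(F')-\log a_y(F)\le\sigma_N(F')-\sigma_N(F).
\]
Thus $a_y(\cdot)$ varies by at most $\delta$ within a bin. By \eqref{branch}, the bin of $f_y$ lies strictly below that of $f'_y$. Let $F_k$ be the largest member of the former and $F_l$ the smallest member of the latter. Then
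\[
f_y\og F_k\prec F_l\og f'_y\qquad\text{and}\qquad a_y(F_l)-a_y(F_k)\ge\delta .
\]
By Lemma \ref{lm:sand}, for $k\le i\le l$ the pair $(F_i,G_j)$ is summable and $p_{F_i,G_j}(y)\ge\delta/2$. Therefore $\sum_{i=k}^{l-1}W_{ij}(y)\ge\delta^3/4$.

\smallskip
By Step 3 and \eqref{budget} there are at most $8IJ/\delta^3$ good vertices. Taking expectations and using Step 1, we get for large $N$
\[
\tfrac12(2N+1)^2\,\P(E)\le8\delta^{-3}\,(4CN/\delta+4)\,(2CN/M+2).
\]
Letting $N\to\infty$ gives $\P(E)\le32C^2/(\delta^4M)$. Since $C$ and $\delta$ do not depend on $M$, this forces $\P(E)=0$, a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:gen}]
By Lemma \ref{lm:H}(a) it suffices to prove Theorem \ref{thm:gen}. Suppose that $\cP^\w\ne\varnothing$ with positive probability.

Define the \emph{peak} of $\mu\in\cP^\w$ as the leftmost maximizer of the probability vector $(\mu(x))_{x\in L_0}$. By invariance under translations along $L_0$, the event $E$ that some $\mu\in\cP^\w$ has its peak at $\zevec$ has positive probability. Select such a $\mu$ as a random state on $E$. For each marked $y\in L_0$, the measure $\mu_y$ has its peak at $y$.

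For distinct marked $y,z\in L_0$ put
\[
\Delta_N(y,z)=d_A(f_y,f_z)+d_A(g_y,g_z),\qquad\text{where }A=(y+B_N)\cup\{z\}.
\]
Let $\Delta_N(y)=\inf_z\Delta_N(y,z)$, with $\inf\varnothing=\infty$. Then $\Delta_N(y)=\Delta_N(\zevec)\circ T_y$. We claim that
\begin{equation}\label{sep}
\Delta_N(\zevec)\longrightarrow\infty\quad\text{on $E$, as $N\to\infty$.}
\end{equation}
On the one hand, by \eqref{prod} and because $\mu_z(z)\ge\mu_z(\zevec)$,
\[
\Delta_N(\zevec,z)\ge\log\frac{\mu_z(z)}{\mu(z)}-\log\frac{\mu_z(\zevec)}{\mu(\zevec)}\ge\log\frac{\mu(\zevec)}{\mu(z)} .
\]
This bound does not depend on $N$, and it tends to infinity as $|z|_1\to\infty$ because $\sum_{z\in L_0}\mu(z)=1$. On the other hand, for each fixed $z$ the measures $\mu$ and $\mu_z$ have different peaks. By \eqref{prod} they have different pairs, and Lemma \ref{lm:pair}(b) gives $\Delta_N(\zevec,z)\to\infty$ as $N\to\infty$. Together these two facts prove \eqref{sep}.

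Take $C$ from Lemma \ref{lm:lin} with $\e=\P(E)/4$, and then fix any $M>0$. Now call a marked vertex $y\in L_0\cap B_N$ \emph{good} if
\[
|\sigma_N(f_y)|\vee|\sigma_N(g_y)|\le CN\qquad\text{and}\qquad\Delta_N(y)>M .
\]
By \eqref{sep}, for large $N$ each of the $2N+1$ vertices of $L_0\cap B_N$ is good with probability at least $\P(E)/2$.

To each good $y$ attach the number
\[
s_y=\sigma_N(f_y)-\sigma_N(g_y)\in[-2CN,2CN].
\]
Let $y\ne z$ be good. By Lemma \ref{lm:pair}(a) and Theorem \ref{thm:anti}, almost surely the differences $\sigma_N(f_y)-\sigma_N(f_z)$ and $\sigma_N(g_y)-\sigma_N(g_z)$ are neither both positive nor both negative. Using \eqref{iso} and $(y+B_N)\cup\{z\}\subset B_{2N}$, we obtain
\[
|s_y-s_z|=|\sigma_N(f_y)-\sigma_N(f_z)|+|\sigma_N(g_y)-\sigma_N(g_z)|\ge\Delta_N(y,z)>M .
\]
So there are almost surely at most $4CN/M+1$ good vertices, and for large $N$
\[
\tfrac12(2N+1)\,\P(E)\le4CN/M+1 .
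\]
Letting $N\to\infty$ and then $M\to\infty$ gives $\P(E)=0$, a contradiction.

Hence $\cP^\w=\varnothing$ almost surely. In such an environment every pure Gibbs measure is carried by straight lines, and by Lemma \ref{lm:dec} so is every bi-infinite Gibbs measure.
\end{proof}

\appendix

\section{Two general facts about planar polymers}\label{app:gen}

In this appendix the weights are arbitrary positive numbers.

\subsection{Path crossing}\label{app:cross}
Inequality \eqref{cross} follows from the switching argument of Karlin and McGregor \cite{KM}. Let $u\og u'$, $x\og x'$, $\pi\in\X_{u,x'}$ and $\pi'\in\X_{u',x}$. Both paths lie in the rectangle $[u_1,x'_1]\times[u'_2,x_2]$. The first joins its left and right sides, and the second joins its bottom and top. So they share a vertex. Exchange the parts of the two paths that follow their first common vertex. This defines an injection of $\X_{u,x'}\times\X_{u',x}$ into $\X_{u,x}\times\X_{u',x'}$ that preserves the product of the weights, and \eqref{cross} follows.

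\subsection{Decomposition into pure measures}\label{app:dec}

\begin{proof}[Proof of Lemma \ref{lm:dec}]
Let $\mu$ be a Gibbs measure, and let $(\nu^\pi)_{\pi\in\X}$ be its regular conditional distribution given $\cT$, so that $\mu=\int\nu^\pi\,\mu(d\pi)$. Let $\kappa_{k,l}$ be the kernel that resamples $X_{k:l}$ from $Q_{X_k,X_l}$. A measure is Gibbs exactly when it is invariant under all these kernels. By the tower property, $\mu(A\,|\,\cT)=E^\mu[\kappa_{k,l}(X,A)\,|\,\cT]$ for $A\in\cC$. As $\cC$ is countable, $\nu^\pi$ is Gibbs for $\mu$-almost every $\pi$.

For $A\in\cC$, \eqref{bmc} says that $Q_{X_{-n},X_n}(A)\to\nu^X(A)$ almost surely under $\mu$. The same then holds under $\nu^\pi$ for almost every $\pi$. The limit is $\cT$-measurable, so for almost every $\pi$ it equals $\nu^\pi(A)$ almost surely under $\nu^\pi$. Hence almost every $\nu^\pi$ is pure.
\end{proof}

\section{The free energy near the axes}\label{app:axes}

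Multiplying all weights by a constant changes neither \eqref{ab} nor the left side of \eqref{H}. So we may assume here that $\E\log Y_\zevec=0$. Put $\varphi(x)=\E\log Z_{\zevec,x}$ for $x\ge\zevec$. This function is finite and vanishes on the axes.

\subsection{Nearly vertical polymers}

\begin{lemma}\label{lm:w}
Assume {\rm(H)} and let $\e>0$. There are $K<\infty$ and $w_n\in L_{-n}$, with both coordinates tending to $-\infty$, such that for every $z\in\Z^2$
\[
\varlimsup_{n\to\infty}\E\,b^{w_n}_z\le\e\qquad\text{and}\qquad\varlimsup_{n\to\infty}\E\log(1/b^{w_n}_z)\le K .
\]
\end{lemma}

\begin{proof}
By \eqref{ab} and translation invariance, $\E\log(1/a^{z-x}_z)=\varphi(x)-\varphi(x-\evec_2)$ for $x\ge\evec_2$. By \eqref{mono} this increment is nonincreasing in $x_2$. Since $\varphi(x_1,0)=0$, it is at most $\varphi(x)/x_2$. The same argument applies horizontally. As $1-a\le\log(1/a)$, we obtain for $x_1,x_2\ge1$
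\[
\E\,b^{z-x}_z\le\frac{\varphi(x)}{x_2}\qquad\text{and}\qquad\E\log\frac1{b^{z-x}_z}\le\frac{\varphi(x)}{x_1}.
\]
Take $w_n=(-\lceil tn\rceil,\lceil tn\rceil-n)$ and $x=z-w_n$. By \eqref{H} we can fix $t\in(0,\frac12)$ so small that $\varlimsup_nn^{-1}\varphi(z-w_n)\le\e/2$ for all $z$. Since $x_1/n\to t$ and $x_2/n\to1-t>\frac12$, the lemma holds with $K=\e/(2t)$.
\end{proof}

\subsection{Independent weights}

\begin{lemma}\label{lm:H}
I.i.d.\ weights satisfy {\rm(H)} in each of the following cases.
\begin{enumerate}[{\rm(a)}]
\item $\E|\log Y_\zevec|<\infty$ and $\E Y_\zevec^{\lambda}<\infty$ for some $\lambda>0$. This covers every inverse-gamma distribution.
\item $\E|\log Y_\zevec|^p<\infty$ for some $p>2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n=|x|_1$ and $m=x_1\wedge x_2$. For $0<\eta<1$ the binomial theorem gives $\binom nm\eta^m\le(1+\eta)^n$, and hence
\begin{equation}\label{binom}
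\log|\X_{\zevec,x}|\le\eta n+m\log(1/\eta).
\end{equation}

(a) For small $\lambda\in(0,1]$, Jensen's inequality and the subadditivity of $s\mapsto s^\lambda$ give
\[
\varphi(x)\le\frac1\lambda\log\E\bigl[(Z_{\zevec,x}/Y_\zevec)^\lambda\bigr]
\le\frac1\lambda\log|\X_{\zevec,x}|+\frac n\lambda\log\E Y_\zevec^\lambda .
\]
Here $\lambda^{-1}\log\E Y_\zevec^\lambda\le\E[(Y_\zevec^\lambda-1)/\lambda]$, and the latter decreases to $\E\log Y_\zevec=0$ as $\lambda\downarrow0$. Given $\e\in(0,1)$, choose $\lambda$ so that it is at most $\e/2$. Then \eqref{binom} with $\eta=\lambda\e/2$ gives \eqref{H}. An inverse-gamma variable with parameter $\theta$ has an integrable logarithm and a finite moment of each order $\lambda<\theta$.

(b) This part is not needed for Theorem \ref{thm:main}. Let $\ell(x)$ be the expected maximum of $\sum_{z\in\pi}\log Y_z$ over $\pi\in\X_{\zevec,x}$. Martin \cite[Section 2]{Mar} proved that if $\E|\log Y_\zevec|<\infty$ and $\int_0^\infty\P(\log Y_\zevec>s)^{1/2}\,ds<\infty$, then $\gamma(\xi)=\lim_kk^{-1}\ell(\lfloor k\xi\rfloor)$ is finite and continuous on the closed quadrant $[0,\infty)^2$. These hypotheses hold in case (b). The function $\gamma$ is homogeneous and vanishes on the axes, so for each $\e>0$ there is $K$ with $\gamma(x)\le\e n+Km$. Superadditivity gives $\ell\le\gamma$. Now \eqref{H} follows from $\varphi(x)\le\log|\X_{\zevec,x}|+\ell(x)$ and \eqref{binom}.
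\end{proof}

\end{document}
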